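\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\heat}{(\partial_t-\Delta)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Classification of ancient Lagrangian mean curvature flows asymptotic to planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the exact ancient Lagrangian mean curvature flows in $\C^2$ whose tangent flow at infinity is a union of any number $m$ of planes with distinct Lagrangian angles, no three of which share a line. Each is a Lagrangian trombone, obtained by gluing Joyce--Lee--Tsui translators along the edges of a graph whose vertices are the planes. For each admissible graph these flows form a $(3m-1)$-parameter family, and for $m\ge3$ they are neither static nor translating.

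In every dimension, and allowing the planes to coincide, we show that flows with distinct angles converge to affine planes exponentially fast. In particular, a non-static flow asymptotic to a plane of multiplicity two is a grim reaper cylinder.
\end{abstract}

\maketitle

\section{Introduction}

Let $L_t$, $t\in I$, be properly immersed Lagrangian submanifolds of $\C^n$ whose position vector $z$ satisfies
\begin{equation}
(\partial_tz)^\perp=H .
\end{equation}
Their space-time track $\cM$ is a Lagrangian mean curvature flow, and it is ancient if $I=(-\infty,t_*)$. For $n=1$ this is the curve shortening flow. Its convex ancient solutions were classified by Daskalopoulos--Hamilton--Sesum \cite{DHS} and Bourni--Langford--Tinaglia \cite{BLT}. Angenent--You \cite{AY} glued grim reapers into trombones, and Choi--Seo--Su--Zhao \cite{CSSZ1,CSSZ2} proved that every other embedded ancient solution of finite entropy is a trombone. They view this as the lowest dimensional case of a problem about Lagrangian singularities: to classify the ancient flows whose tangent flow at infinity consists of several planes, possibly with multiplicity.

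We study this problem for \emph{exact ancient flows}. By this we mean that the entropy is finite, the Lagrangian angle is single-valued and bounded, and the Liouville form is exact on $L_t$. By Neves \cite{N} and Lambert--Lotay--Schulze \cite{LLS}, a tangent flow at infinity is then a sum of special Lagrangian cones, and of planes when $n=2$. If only one angle occurs, the flow is static. The earlier results on non-static flows concern two distinct planes. In the almost calibrated case, a transverse pair is excluded in \cite{LLS}. Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} showed that a pair meeting along a line forces the flow to translate. Such translators were constructed by Joyce--Lee--Tsui \cite{JLT} and recently classified in \cite{T}. Our main theorem allows any number of planes.

\begin{theorem}\label{thm:main}
Let $\cM$ be a connected exact ancient flow in $\C^2$. Suppose that a tangent flow at infinity is a union of $m\ge2$ distinct planes with distinct Lagrangian angles, no three of which contain a common line. Then, for all sufficiently negative times, $\cM$ is a Lagrangian trombone.
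\end{theorem}

To describe these flows, fix Lagrangian planes $P_1,\dots,P_m$ with angles $\theta_1,\dots,\theta_m\in\R$ as in the theorem. Choose offsets $a_i\in P_i^\perp$ and put $\Pi_i=a_i+P_i$. Choose also shifts $b_i\in\R$, which matter only up to a common constant. We call a pair $\{i,j\}$ \emph{admissible} if
\[
P_i\cap P_j\text{ is a line }\R e,\qquad \Pi_i\cap\Pi_j=\emptyset,\qquad |\theta_i-\theta_j|<\pi .
\]
An admissible pair determines a Joyce--Lee--Tsui translator $\cJ_{ij}$ asymptotic to $\Pi_i\cup\Pi_j$. Its velocity is
\begin{equation}\label{eq:T}
T_{ij}=\frac{\theta_i-\theta_j}{\langle J(a_i-a_j),e\rangle}\,e,
\end{equation}
and its position is fixed by $b_i-b_j$. A \emph{datum} consists of $(P_i,\theta_i,a_i,b_i)_{i=1}^m$ and a connected graph $G$ on $\{1,\dots,m\}$ whose edges are admissible pairs. The \emph{Lagrangian trombone} of a datum is the flow given by the next theorem. As $t\to-\infty$ it looks like $\bigcup\Pi_i$, except that for each edge of $G$ two planes are joined by $\cJ_{ij}$.

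\begin{theorem}\label{thm:exist}
For each datum there is a connected exact ancient flow of entropy $m$ and bounded curvature which is exponentially close, as $t\to-\infty$, to the glued family of Section~\ref{sec:exist}. Each flow in Theorem~\ref{thm:main} arises from exactly one datum.
\end{theorem}

Thus, for fixed planes, angles and graph, the flows form a $(3m-1)$-parameter family.

\begin{corollary}\label{cor:new}
For each $m\ge3$ there are connected, almost calibrated, exact ancient flows in $\C^2$ of entropy $m$ which are neither static nor translating.
\end{corollary}

The analytic core of the classification holds in every dimension and allows any multiplicity.

\begin{theorem}\label{thm:asymp}
Let $\cM$ be an exact ancient flow in $\C^n$ with a tangent flow at infinity $P_1+\dots+P_m$, where the planes have distinct Lagrangian angles and may coincide. Then the tangent flow at infinity is unique. Moreover, there are affine planes $\Pi_i=a_i+P_i$ and $c>0$ such that, for $t\ll0$, $L_t\cap B_{c|t|}$ consists of $m$ graphs over $\Pi_1,\dots,\Pi_m$ which are $O(e^{ct})$ with all derivatives.
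\end{theorem}

\begin{corollary}\label{cor:mult}
Let $\cM$ be a connected exact ancient flow in $\C^n$ whose tangent flow at infinity is a plane $P$ of multiplicity $m$.
\begin{enumerate}
\item If $m=2$, then $\cM$ is a static special Lagrangian or the product of a grim reaper and $\R^{n-1}$.
\item If the $m$ angles are distinct, then $L_t\subset P+\operatorname{conv}\{a_1,\dots,a_m\}$. If also $n\ge m$, then $\cM$ splits off a factor $\R^{n-m+1}$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:low}
A connected exact ancient flow in $\C^2$ of entropy less than $3$ is a static special Lagrangian, a grim reaper plane, or a Joyce--Lee--Tsui translator.
\end{corollary}

For two distinct planes, Corollary~\ref{cor:low} overlaps with \cite{LLS,LSS,T}, and what it adds to them is the double plane. We do not classify the flows with a repeated angle, or those in which three planes share a line. For the latter we prove only Theorem~\ref{thm:asymp} and Corollary~\ref{cor:mult}.

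The plan of the proof is that of \cite{CSSZ2}: we find the asymptotes, then the necks, and then compare with a glued solution as in \cite{AY}. The Sturm theory and the avoidance principle used there are not available. Instead we separate sheets by the primitive of the Liouville form, an idea of Neves \cite{N}. The main difficulty is that the planes might rotate slowly, driven by necks just outside the parabolic region. For two planes, \cite{LSS} excludes this by finding a point whose density equals the entropy. For more planes there is no such point, and we use a quantitative substitute (Lemma~\ref{lem:pinch}).

\section{Preliminaries and Notations}

\subsection{Flows and monotonicity}
A flow is a smooth $(n+1)$-manifold $\cM$ with a proper map $(z,t)$ to $\C^n\times(-\infty,t_*)$, whose time slices $L_t$ are immersed Lagrangians moving by mean curvature. It is connected if its slices are. We write $z_j=x_j+iy_j$, $\Omega=dz_1\wedge\dots\wedge dz_n$ and $\lambda=\langle Jz,dz\rangle$, and $\partial_t$ denotes the derivative along normal trajectories. An exact ancient flow has finite entropy and carries smooth functions $\theta,\beta$, with $\theta$ bounded, such that
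\[
\Omega|_{L_t}=e^{i\theta}dV,\qquad d\beta=\lambda|_{L_t},\qquad \heat\beta=-2\theta .
\]
The last equation only normalizes the primitive \cite{N}. We have $H=J\nabla\theta$ and $\Delta\beta=\langle Jz,H\rangle$. The coordinates, $\theta$ and $\beta+2t\theta$ are caloric. The recentered primitive $\beta_{z_0}=\beta-\langle Jz_0,z\rangle$ solves the same equation as $\beta$, and $|\nabla\beta_{z_0}|\le|z-z_0|$. Under parabolic rescaling, $\beta$ scales like $t$.

For $X=(z_0,t_0)$ put
\[
\rho_X=(4\pi(t_0-t))^{-n/2}e^{-|z-z_0|^2/4(t_0-t)},\qquad V_X=H+\frac{(z-z_0)^\perp}{2(t_0-t)} .
\]
We omit $X$ when it is the space-time origin. Huisken's formula \cite{H,E} reads
\begin{equation}\label{eq:H}
\frac d{dt}\int_{L_t}f\rho_X=\int_{L_t}\big(\heat f-f|V_X|^2\big)\rho_X .
\end{equation}
Inserting cut-off functions gives two standard consequences. Here a subcaloric function may be, locally, a maximum of smooth ones.
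\begin{itemize}
\item[(M1)] If $f\ge0$ is subcaloric and grows polynomially, then $\int f^2\rho_X$ is nonincreasing. It bounds $f(p)^2$ when $X$ is the position of $p\in\cM$. Hence $f\equiv0$ if these integrals tend to $0$ as $t\to-\infty$.
\item[(M2)] Let $0\le f\le1$ be subcaloric in $B_r(z_0)\times[t_0-s,t_0]$, where $s\le r^2$. Let $\zeta$ be a cut-off function for $B_r(z_0)$ which equals $1$ on $B_{r/2}(z_0)$. Then $\int f^2\zeta^2\rho_X$ increases by at most $Ce^{-cr^2/s}$ on this time interval.
\end{itemize}

White's theorem \cite{W} states that a smooth proper flow whose Gaussian density ratios are close enough to $1$ in a parabolic ball has scale-invariant curvature bounds, of all orders, in a smaller ball.

We also use \cite[Theorem 3.1]{LLS}, which does not require exactness. Every blow-down sequence of an ancient flow with bounded angle and finite entropy has a subsequence such that, for each $t<0$, $\phi\in C_c^\infty$ and $f\in C^2$,
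\begin{equation}\label{eq:neves}
\int_{L^k_t}f(\theta)\phi\longrightarrow\sum_if(\theta_i)\int_{C_i}\phi .
\end{equation}
Here the $C_i$ are special Lagrangian integral cones with distinct angles $\theta_i$, and the set of angles does not depend on the sequence. The densities of the $C_i$ add up to the entropy. A cone of density one is a plane, and for $n=2$ every $C_i$ is a sum of planes.

\begin{lemma}\label{lem:reg}
Let flows in $\C^2$ with uniformly bounded angle and entropy converge to a Brakke flow whose Gaussian densities are all less than $2$. Then the convergence is smooth.
\end{lemma}

\begin{proof}
Otherwise the point selection of \cite{W} gives a nonflat smooth ancient flow with bounded angle and entropy less than $2$. Its entropy is an integer by \eqref{eq:neves}, hence $1$. So it is flat, a contradiction.
\end{proof}

Finally, for $\Lambda\ge1$ and $d\ge0$ we define the past cone
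\[
\cP(X,d)=\{(z,t):t\le t_0,\ |z-z_0|\le d+(t_0-t)/\Lambda\}
\]
and its barrier
\[
\Psi=\exp\Big[a\Big(\sqrt{(4n\Lambda)^2+|z-z_0|^2}-d-\frac{t_0-t}\Lambda\Big)\Big],\qquad a=\frac1{4\Lambda}.
\]
Then $\Psi>1$ on the lateral boundary of $\cP(X,d)$, and $\Psi(X)=e^{n-ad}$. On any flow,
\begin{equation}\label{eq:Psi}
\heat\Psi\ge\Big(\frac a\Lambda-a^2-\frac a{4\Lambda}\Big)\Psi=\frac a{2\Lambda}\Psi .
\end{equation}

\subsection{Potentials}
We recall the usual reduction of the flow to a scalar equation. Let $N_t$ be exact Lagrangians with position $z'$, angle $\theta'$ and primitive $\beta'$, parametrized by normal trajectories. Assume that the family has bounded geometry in space-time. Put
\[
g'=-\tfrac12\big(\partial_t\beta'-\langle Jz',\partial_tz'\rangle\big).
\]
The normal velocity is $J\nabla g'$. So $N_t$ is a flow with normalized primitive exactly when the \emph{error} $\mathfrak e=g'-\theta'$ vanishes.

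Let $z=z'+J\xi$ be a small normal graph which is exact with primitive $\beta$, and define $g$ in the same way. The \emph{potential} of the graph is $f=\beta-\beta'-\langle Jz',z\rangle$. It is unchanged when both primitives are recentered. Differentiation gives
\[
df=-2\xi^\flat+\langle J\xi,A(\cdot,\xi)\rangle,\qquad
\partial_tf=-2(g-g')+\langle J\xi,\nabla_\xi^\perp\partial_tz'\rangle .
\]
Conversely, the first identity determines $\xi$ from any $C^2$-small $f$, and the resulting graph is exact with potential $f$. Since $\theta-\theta'=\operatorname{div}\xi+O(|\xi|^2+|\nabla\xi|^2)$, the graph is a flow if and only if
\begin{equation}\label{eq:pot}
\heat f=2\mathfrak e+Q(\nabla f,\nabla^2f).
\end{equation}
Here $Q$ also depends on the base point, has uniformly bounded derivatives, and vanishes to second order at $(0,0)$.

We regard $\Pi_i=a_i+P_i$ as a static flow with angle $\theta_i$ and primitive
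\begin{equation}\label{eq:static}
\langle Ja_i,z\rangle+b_i-2t\theta_i .
\end{equation}

\subsection{Joyce--Lee--Tsui translators}
The equation $\kappa''+\kappa+1/\kappa=0$ has the first integral $\kappa'^2+\kappa^2+2\log\kappa$. A positive solution with maximum $\mu$ lives on an interval of length
\[
2\int_0^1\big(1-v^2+2\mu^{-2}\log(1/v)\big)^{-1/2}dv ,
\]
which increases from $0$ to $\pi$ with $\mu$. So each interval $(\theta_1,\theta_2)$ of length less than $\pi$ carries a unique positive solution $\kappa(\theta)$ vanishing at both ends. Put $\gamma=e^{i\theta}(-\kappa'+i\kappa)$. Then
\begin{equation}\label{eq:gamma}
\gamma'=e^{i\theta}/\kappa,\qquad \gamma''=\gamma/\kappa^2,\qquad \Imm(\bar\gamma\gamma')=-1,\qquad \kappa=Ce^{-|\gamma|^2/2}.
\end{equation}
Thus $\gamma$ is an expanding curve with curvature $\kappa$, contained in the sector $\theta_2<\arg\gamma<\theta_1+\pi$. Let $\varsigma$ be the distance from $\theta$ to the ends of the interval. Since $\kappa$ is concave, $\kappa\ge c\varsigma$. Hence
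\begin{equation}\label{eq:gammabd}
|\gamma|^2\le C+2\log(1/\varsigma),\qquad \kappa\le C\varsigma^{1/2},
\end{equation}
with constants that are locally uniform in $\theta_2-\theta_1$.

The translator of \cite{JLT} is
\[
\cJ=\big\{\big(r\gamma(\theta),\ \tfrac12(|\gamma(\theta)|^2-r^2)-i\theta\big):r\in\R,\ \theta_1<\theta<\theta_2\big\}.
\]
It is a properly embedded Lagrangian copy of $\R^2$ with angle $\theta=-y_2$, and it translates with velocity $\partial_{x_2}$. Its asymptotic planes are
\begin{equation}\label{eq:normal}
e^{i\theta_l}\R\times(\R-i\theta_l),\qquad l=1,2 .
\end{equation}

\begin{lemma}\label{lem:J}
The surface $\cJ$ has bounded geometry and quadratic area growth.
\begin{enumerate}
\item Outside any circular cone about the negative $x_2$-axis and a large ball, $\cJ$ consists of two graphs over the planes \eqref{eq:normal}. For suitable constants in \eqref{eq:static}, their potentials decay exponentially in $|z|$ with all derivatives.
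\item If $z_k\in\cJ$ and $x_2(z_k)\to-\infty$, then $\cJ-z_k$ subconverges smoothly to a single plane.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be arclength on $\gamma$. The metric of $\cJ$ is $(r^2+|\gamma|^2)(dr^2+ds^2)$, and the second derivatives of the parametrization are $O(1+|r|)$. So $|A|\le C(r^2+|\gamma|^2)^{-1/2}$, and the first assertions follow.

On $\cJ$ we have $|\gamma|^2=x_2+(x_2^2+|z_1|^2)^{1/2}$, which is at least $c|z|$ outside a cone. So (1) follows from $\kappa=Ce^{-|\gamma|^2/2}$.

The slice $\{x_2=-X\}$ projects to the two curves $\pm(2X+|\gamma|^2)^{1/2}\gamma$. Their tangent angles are $\theta+O(1/X)$ modulo $\pi$, so they are uniformly Lipschitz graphs. They lie in opposite sectors, at distance at least $c\sqrt X$ from each other. Together with the decay of $A$, this gives (2).
\end{proof}

An element of $SU(2)$, a translation and a dilation put any admissible pair in the form \eqref{eq:normal}. Shifting the translating solution in time by $s$ changes the difference of the two constants in (1) by $2s(\theta_2-\theta_1)$. So exactly one shift has the constants $b_i,b_j$. This is the flow $\cJ_{ij}$.

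\section{Sharp asymptotic behavior of sheets}

\subsection{Setting up}
In this section $\cM$ is as in Theorem~\ref{thm:asymp}, and constants may depend on $\cM$. The entropy is $m$, and $m$ angles occur in \eqref{eq:neves}. So every tangent flow at infinity is a sum of $m$ planes with angles $\theta_1,\dots,\theta_m$. We may assume $m\ge2$. Put
\[
\vartheta=\min_i|\theta-\theta_i|,\qquad \eta=\tfrac14\min_{i\ne j}|\theta_i-\theta_j| .
\]
A \emph{neck point} is a point of $\cM$ where $\vartheta\ge\eta$. A subset of space-time is \emph{free} if it contains no neck point. In a free region the \emph{sheets} $L^i=\{|\theta-\theta_i|<\eta\}$ are disjoint proper flows, and $\vartheta$ is subcaloric.

\begin{lemma}[separation by the primitive]\label{lem:action}
There is $C_0$ with the following property. Let $p_0\in\cM$ have position $X=(z_0,t_0)$, let $r>0$ and $0<h<1$, and put
\[
\Sigma=\big\{p\in L_{t_0-hr^2}:|z(p)-z_0|<r,\ |\beta_{z_0}(p)-\beta_{z_0}(p_0)|<r^2\big\}.
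\]
Then $|\theta(p_0)-\theta_i|^2\le\int_\Sigma|\theta-\theta_i|^2\rho_X+C_0h$ for each $i$.
\end{lemma}

\begin{proof}
Let $\psi$ be the product of cut-off functions of $(z-z_0)/r$ and of $(\beta_{z_0}-\beta_{z_0}(p_0))/r^2$. On its support $|\nabla\beta_{z_0}|\le r$. So $|\nabla\psi|^2+|\heat\psi|\le Cr^{-2}$. Absorbing the cross term into $-2\psi^2|\nabla\theta|^2$, we get
\[
\heat\big(\psi^2(\theta-\theta_i)^2\big)\le Cr^{-2}.
\]
Now integrate \eqref{eq:H}.
\end{proof}

Fix $h_0\in(0,1)$ with $C_0h_0\le\eta^2/2$. The lemma has the following consequence.
\begin{itemize}
\item[(S)] If $p_0$ is a neck point, $h=h_0$, and $\vartheta\le\eta/(2\sqrt m)$ on $\Sigma$, then $\Sigma$ meets two different sheets.
\end{itemize}

\begin{proposition}[smooth sheets]\label{prop:sheets}
Along every convergent blow-down sequence, $\vartheta\to0$ locally uniformly in $\{t<0\}$, and each sheet converges smoothly to one plane.
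\end{proposition}

\begin{proof}
Let $u=\beta+2t\theta$, so that $|\nabla u|=2|t||V|$. For a scale $R$ put $f=\Phi(u/R^2)$, where $\Phi(s)=s^2/(1+s^2)$. Since $0\le\Phi\le1$ and $|\Phi''|\le2$, formula \eqref{eq:H} gives, for $R^2t<t_1<0$,
\[
\int_{L_{R^2t}}f\rho\le\int_{L_{t_1}}f\rho+(8t^2+1)\int_{-\infty}^{t_1}\!\!\int|V|^2\rho .
\]
The last integral is finite. Let $R\to\infty$ and then $t_1\to-\infty$. We find that, on the rescaled flows, $\beta+2t\theta\to0$ in measure at each time $t<0$. By \eqref{eq:neves}, the pair $(\theta,\beta)$ approaches the set $\{(\theta_i,-2t\theta_i)\}$ in measure.

Let $p_k$ be points of the rescaled flows whose positions converge to $(z_0,t_0)$, with $t_0<0$. Apply Lemma~\ref{lem:action} at $p_k$, with $\Sigma$ at the fixed time $t_0-hr^2$. On $\Sigma$ we have $|\beta-\beta(p_k)|\le r^2+|z(p_k)|r$. For small $r$, at most one index $i$ is compatible with this bound. Hence $\limsup\vartheta(p_k)^2\le C_0h$, and $h$ is arbitrary.

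So the sheets are separate flows on compact sets. By \eqref{eq:neves}, each converges to a plane with multiplicity one. White's theorem makes the convergence smooth.
\end{proof}

\subsection{Polynomial decay}
For $t\ll0$ we define the flatness $E(t)$ as follows. Rescale so that $t=-1$, and write each sheet as a graph over some $n$-plane through the origin. Take the largest spatial $C^1$ norm of these graphs on $B_2\times[-2,-1]$, and minimize it over the planes. By Proposition~\ref{prop:sheets}, $E(t)\to0$ as $t\to-\infty$.

The next lemma bounds the dissipation in the whole past, including all necks, by this local quantity.

\begin{lemma}[entropy pinching]\label{lem:pinch}
Rescale as above, and let $X=(0,s)$ with $-\frac32\le s\le-1$. Then
\[
\int_{-\infty}^{-2}\int_{L_t}|V_X|^2\rho_X\,dt=m-\int_{L_{-2}}\rho_X\le CE^2 .
\]
\end{lemma}

\begin{proof}
The equality is \eqref{eq:H}. Let $\zeta$ be a radial cut-off function for $B_1$ which equals $1$ on $B_{1/2}$. Apply \eqref{eq:H} to $1-\zeta$ on $[-2,s)$ and discard the term with $V_X$. This gives
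\[
\int_{L_{-2}}\rho_X\ge\int_{L_{-2}}\zeta\rho_X-\int_{-2}^s\int_{L_t}\tr_{L_t}(D^2\zeta)\,\rho_X\,dt .
\]
The right side involves only the $m$ sheets in $B_1$. A static plane through the origin contributes exactly $1$ to it. The graph of $y$ over such a plane contributes integrals of smooth functions of $(x,t,y,Dy)$, because $\rho_X$ is smooth on the support of $D^2\zeta$ up to time $s$. By reflection in the plane, these functions are even in $(y,Dy)$. So each sheet contributes at least $1-CE^2$.
\end{proof}

\begin{proposition}\label{prop:poly}
There is $\alpha>0$ such that, for $t\ll0$,
\begin{equation}\label{eq:I}
\int_{L_t}\vartheta^2\rho\le C|t|^{-\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
We first show that $E(16t)\le E(t)/2$ for $t\ll0$. Take any sequence $t_k\to-\infty$, put $E_k=E(t_k)$, and rescale so that $t_k=-1$. We may assume $E_k>0$, since otherwise Lemma~\ref{lem:pinch} shows that the sheets are static planes. Let $y_k$ describe one sheet over its optimal plane. Then $y_k\to0$ smoothly on compact subsets of $\R^n\times(-\infty,0)$.

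The vectors $H$ and $z^\perp$ are the normal parts of $\partial_ty_k$ and $y_k-x\cdot Dy_k$. Apply Lemma~\ref{lem:pinch} with $s=-1$ and with $s=-\frac32$. It bounds both functions by $CE_k$ in $L^2$ on each compact subset of $\{t\le-2\}$. We have $|y_k|\le E_k$ on $B_2\times\{-2\}$. Integrating in time and then along rays, we bound $y_k$ in the same way. Now $y_k$ solves the linear equation $\partial_ty=g^{ab}\partial_a\partial_by$, with $g^{ab}\to\delta^{ab}$. So a subsequence of $y_k/E_k$ converges smoothly on $\{t<-2\}$ to a solution $y$ of the heat equation.

For both values of $s$, the function $Z_s=2(s-t)\partial_ty+y-x\cdot Dy$ is caloric. By Fatou's lemma,
\[
\int_{-\infty}^{-2}(s-t)^{-2}\int_{\R^n}|Z_s|^2\rho_{(0,s)}\,dx\,dt<\infty .
\]
A Hermite component of $Z_s$ of degree $l$ has squared Gaussian norm proportional to $(s-t)^l$. So only $l=0$ occurs, and $Z_s$ is constant. Subtracting the two identities shows that $\partial_ty$ is constant. Differentiating either one in $t$ then gives $\partial_ty=0$. Hence $y-x\cdot Dy$ is constant, and $y$ is affine. The bound at $t=-2$ gives $|y(0)|\le1$. Tilting the plane by the linear part of $E_ky$, we obtain $E(16t_k)\le(\frac14+o(1))E_k$. This proves the claim, and so $E(t)\le C|t|^{-1/4}$.

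In the rescaled picture, Lemma~\ref{lem:pinch} gives the first of the bounds
\[
\int_{-4}^{-2}\!\int|H|^2e^{-|z|^2/2}\le CE^2,\qquad \int_{-4}^{-2}\!\int|H|^2e^{-|z|^2/32}\le C .
\]
The second is \eqref{eq:H} for $\theta^2$ with center $(0,6)$. By H\"older's inequality, $\int_{-4}^{-2}\int|H|^2\rho$ is bounded by a positive power of $E$. Summing over dyadic scales gives $\int_{-\infty}^t\int|H|^2\rho\le C|t|^{-\alpha}$ for some $\alpha>0$.

Finally, let $\Phi(\theta)$ be smooth and comparable to $\vartheta^2$. Then $\frac d{dt}\int\Phi\rho\le C\int|H|^2\rho$, and $\int\Phi\rho\to0$ as $t\to-\infty$. This proves \eqref{eq:I}.
\end{proof}

\subsection{Graphical radius}

\begin{lemma}\label{lem:radius}
The tangent flow at infinity is unique. Moreover, there is $c_1\in(0,\frac12]$ with the following property. If \eqref{eq:I} holds for some $\alpha>0$, and $\nu=\min\{c_1\alpha,1\}$, then all neck points with $t\ll0$ satisfy $|t|\le C|z|^{2-\nu}$.
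\end{lemma}

\begin{proof}
\emph{Step 1: the parabolic region.} By Proposition~\ref{prop:sheets} and interior estimates, $|\nabla^l(\theta-\theta_i)|\le C|t|^{-(l+\alpha)/2}$ on $L^i\cap B_{4\sqrt{|t|}}$. Along a normal trajectory, the tangent plane turns with speed at most $C|\nabla^2\theta|$, and
\begin{equation}\label{eq:traj}
\partial_tz=J\nabla\theta,\qquad \partial_t(\beta+2t\theta_i)=\langle z,\nabla\theta\rangle-2(\theta-\theta_i).
\end{equation}
So along each trajectory in $L^i$ the tangent plane converges as $t\to-\infty$, with error $O(|t|^{-\alpha/2})$. By Proposition~\ref{prop:sheets}, the limit is the same plane $P_i$ for all of them. This proves uniqueness.

Integrate \eqref{eq:traj} along one fixed trajectory, starting at a fixed time. Then integrate along the sheet, using $|\nabla\beta|=|z^\perp|$. Since $\nu<\alpha$ and $\nu\le1$, we get
\begin{equation}\label{eq:dev}
R\dist(z,P_i)+|\beta+2t\theta_i|\le CR^{2-\nu}
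\end{equation}
on $L^i\cap B_{2R}$ at time $t=-R^2$, for all large $R$.

\emph{Step 2: choice of a neck point.} Let $C_P$ be such that $\dist(z,P_i\cap P_j)\le C_P(\dist(z,P_i)+\dist(z,P_j))$ for all $i,j$. Fix $\epsilon\in(0,1)$ with $(2+8C_P)\epsilon<\eta$, and put $h=h_0\epsilon$. Suppose that there are neck points with $t\to-\infty$ and $|z|^{2-\nu}/|t|\to0$.

Given such a point $(z_0,t_0)$, put $R=|z_0|$ and $t_1=(1+h)t_0$. If the cylinder
\[
B_{(1+h/4)R}\times(-\infty,t_1]
\]
contains a neck point, we move to it and repeat. Each move decreases $|z|^2/|t|$ by a definite factor and does not increase $|z|^{2-\nu}/|t|$. By Proposition~\ref{prop:sheets}, $|z|^2/|t|\to\infty$ on neck points as $t\to-\infty$, so the process stops. Thus we may assume that the cylinder is free, that $R^{2-\nu}=o(|t_0|)$, and that $|t_0|=o(R^2)$.

\emph{Step 3: estimates in the cylinder.} Each estimate below holds after decreasing the radius of the cylinder by $hR/32$. At times $t\le-\delta R^2$, with $\delta>0$ fixed, the sheets are almost flat by Proposition~\ref{prop:sheets}. For small $\delta$, (M2) and White's theorem show that each sheet has bounded geometry at scale $R$ up to time $t_1$.

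Put $s=2R^2/(\alpha\log R)$. For $s\le|t|\le3R^2$ we have $\rho\ge cR^{-n-\alpha/2}$ on $B_{2R}$. So \eqref{eq:I} and the interior estimate at scale $\sqrt s$ give $\vartheta^2\le CR^{-\alpha}$ for $s\le|t|\le2R^2$. At later times, (M2) gives
\[
\vartheta^2\le CR^{-\alpha}+Ce^{-ch^2R^2/s}.
\]
Hence $\vartheta\le CR^{-c_1\alpha}$ on $[-2R^2,t_1]$, where $c_1$ depends on $h$ but not on $\alpha$. Interior estimates give $|\nabla\theta|\le CR^{-1-c_1\alpha}$ on $[-R^2,t_1]$. Integrating \eqref{eq:traj}, we see that \eqref{eq:dev} still holds at time $t_1$ in $B_{(1+h/16)R}$.

\emph{Step 4: contradiction.} Apply (S) at $(z_0,t_0)$ with $r^2=\epsilon|t_0|$. At time $t_1$ we find $p\in L^i$ and $q\in L^j$ in $B_r(z_0)$, with $i\ne j$ and $|\beta_{z_0}(p)-\beta_{z_0}(q)|\le2r^2$. By \eqref{eq:dev}, there is $z_0'\in P_i\cap P_j$ with $|z_0-z_0'|\le4C_Pr$. The function $\langle Jz_0',\cdot\rangle$ vanishes on $P_i$ and on $P_j$, so it is $o(|t_0|)$ at $p$ and at $q$. Therefore
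\[
2|t_1||\theta_i-\theta_j|\le|\beta(p)-\beta(q)|+o(|t_0|)\le(2+8C_P)r^2+o(|t_0|).
\]
This contradicts the choice of $\epsilon$.
\end{proof}

\begin{proposition}[linear radius]\label{prop:linear}
There is $c_0>0$ such that $\{|z|\le c_0|t|\}$ is free for $t\ll0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:poly} and Lemma~\ref{lem:radius}, $\{|z|^2\le|t|^{1+\sigma}\}$ is free for some $\sigma>0$ and $t\ll0$. For an integer $N\ge1$ put
\[
\Psi_N=(|z|^2+C_N|t|)^N|t|^{-N(1+\sigma)},\qquad C_N=(2n+4N)/\sigma .
\]
A direct computation gives $\heat\Psi_N\ge0$, and $\Psi_N>1$ at all neck points with $t\ll0$. So $(\vartheta-\Psi_N\sup\vartheta)_+$ is subcaloric, and it vanishes by (M1). Hence \eqref{eq:I} holds with $\alpha=2\sigma N$. For large $N$, Lemma~\ref{lem:radius} applies with $\nu=1$.
\end{proof}

\begin{proposition}[exponential convergence]\label{prop:exp}
There are static planes $\Pi_i=a_i+P_i$, with primitives \eqref{eq:static}, with the following property. Let $\Lambda\ge2/c_0$. Suppose that $\cP(X,d)$ is free and $d\ge C(\Lambda)$. Then, in the backward unit neighborhood of $X$, the flow consists of graphs over the planes $\Pi_i$, one for each plane. Their potentials satisfy
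\[
|\nabla^lf_i|\le C(l,\Lambda)\,e^{-ad},\qquad l\ge0 .
\]
\end{proposition}

\begin{proof}
Consider the functions $(|\theta-\theta_i|-\eta\Psi)_+$ and $(1-\Psi)_+$ on $L^i\cap\cP(X,d)$, extended by zero. They are subcaloric by \eqref{eq:Psi}. As $t\to-\infty$, their Gaussian norms tend to $0$ and $1$. By (M1), the first function vanishes. The second shows that the density ratios of $L^i$ at scales up to $1$ are close to $1$ wherever $\Psi$ is small enough. There, White's theorem bounds the curvature, and interior estimates give $|\nabla^l(\theta-\theta_i)|\le C_l\Psi$.

Along backward trajectories $\Psi$ decays exponentially. So $L^i_t$ converges smoothly, as $t\to-\infty$, to a complete minimal submanifold of entropy one. This is an affine plane $\Pi_i$, and it is parallel to $P_i$. By \eqref{eq:traj}, $\beta+2t\theta_i$ converges as well, which defines $b_i$. Neither limit depends on the cone, and free cones exist by Proposition~\ref{prop:linear}.

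Following the trajectories forward from $t=-\infty$ shows that $L^i$ is a graph over $\Pi_i$ near $X$. Its potential satisfies $\partial_tf_i=-2(\theta-\theta_i)$ and tends to $0$ as $t\to-\infty$. Integration gives the estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
Uniqueness is part of Lemma~\ref{lem:radius}. If $t\ll0$ and $|z|\le c_0|t|/2$, then $\cP((z,t),c_0|t|/2)$ is free by Proposition~\ref{prop:linear}. Now apply Proposition~\ref{prop:exp}.
\end{proof}

\section{Location and shape of the necks}

From now on $\cM$ is as in Theorem~\ref{thm:main}. Let $S$ be the set of pairs $\{i,j\}$ such that $P_i\cap P_j$ is a line and $\Pi_i\cap\Pi_j=\emptyset$. Since $P_i+P_j=(Je)^\perp$, the second condition says that the denominator in \eqref{eq:T} is nonzero. So $T_{ij}$ is defined for every pair in $S$.

\subsection{First neck points}

\begin{proposition}[location]\label{prop:loc}
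For each large $\Lambda$ there is $C_1$ with the following property. If $X$ is a neck point with $t\ll0$, then $\cP(X,0)$ contains a neck point $(z',t')$ such that $|z'-t'T_{ij}|<C_1$ for some $\{i,j\}\in S$.
\end{proposition}

\begin{proof}
Given a neck point $(z_0,t_0)$, we move to a neck point in $\cP((z_0,t_0-1),0)$ if there is one, and repeat. All these points lie in $\cP(X,0)$. An infinite chain would enter the free region of Proposition~\ref{prop:linear}. So we reach a neck point $(z_0,t_0)$ for which $\cP((z_0,t_0-1),0)$ is free.

Fix $r$ large, depending on $\Lambda$. Proposition~\ref{prop:exp} applies in $B_r(z_0)$ at time $t_0-h_0r^2$, with $d\ge(h_0r^2-1)/\Lambda-r$. By (S), two planes $\Pi_i,\Pi_j$ pass within $O(1)$ of $z_0$, and their primitives recentered at $z_0$ differ there by $O(1)$. Since $|z_0|\ge c_0|t_0|$ is large, $P_i\cap P_j$ is a line $\R e$, and $z_0=se+O(1)$ for some $s\in\R$.

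Moving the center and the points by $O(1)$ changes the difference of the primitives by $O(1)$. By \eqref{eq:static}, the primitive of $\Pi_i$ recentered at $se$ has the value $2s\langle Ja_i,e\rangle+b_i-2t\theta_i$ at the point $se+a_i$. Hence
\[
s\langle J(a_i-a_j),e\rangle=t_0(\theta_i-\theta_j)+O(1).
\]
For $t_0\ll0$, this forces $\{i,j\}\in S$ and $z_0=t_0T_{ij}+O(1)$.
\end{proof}

Thus, for $t\ll0$, all neck points of $L_t$ lie in the sets
\[
\cB_{ij}(t)=\bigcup_{s\le t}B\big(sT_{ij},\,C_1+(t-s)/\Lambda\big),\qquad\{i,j\}\in S .
\]
Each is a neighborhood of a convex cone with vertex $tT_{ij}$, axis $-T_{ij}$ and opening $O(1/\Lambda)$. No three planes share a line. So for large $\Lambda$, each $\cB_{ij}(t)$ is at distance at least $c|t|$ from the other cones and from the other planes. If $d<\dist(z,\bigcup\cB_{ij}(t))$, then $\cP((z,t),d)$ is free. By Proposition~\ref{prop:exp},
\begin{equation}\label{eq:outside}
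|\nabla^lf_i|\le C_l\,e^{-a\dist(z,\,\bigcup\cB_{ij}(t))}
\end{equation}
outside a bounded neighborhood of the cones.

\subsection{Rigidity of the translator}
The next statement is a form of the uniqueness of $\cJ$; compare \cite{T}. We include a short proof, because we need it for immersed surfaces which are not known to be almost calibrated.

\begin{proposition}\label{prop:rigid}
Let $L\subset\C^2$ be a connected, properly immersed Lagrangian of finite entropy. Suppose that its angle $\theta=-y_2$ has range $(\theta_1,\theta_2)$, where $\theta_2-\theta_1\notin\pi\mathbb Z$. Put $\vartheta=\min_l|\theta-\theta_l|$ and $\cB=\{x_2\le C-c|z_1|\}$. Suppose that, outside $\cB$, both $\vartheta$ and the distance to the corresponding plane \eqref{eq:normal} are at most $Ce^{-a\dist(z,\cB)}$. Then $\theta_2-\theta_1<\pi$, and $L$ is a translate of $\cJ$ in the $x_2$-direction.
\end{proposition}

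\begin{proof}
The surface translates with velocity $T=\partial_{x_2}$. Put $\cL=\Delta+\langle T,\nabla\,\cdot\,\rangle$, so that $\cL$-subharmonic functions are subcaloric on $L+tT$. We have $\cL z_1=\cL\theta=0$, $\cL x_2=1$ and $|\nabla x_2|^2+|\nabla\theta|^2=1$.

Suppose that $[\theta_0,\theta_0+\pi]\subset(\theta_1,\theta_2)$ for some $\theta_0$. On $U=\{\theta_0<\theta<\theta_0+\pi\}$, the function $w=x_2+\log\sin(\theta-\theta_0)$ satisfies
\[
\cL w=\big\langle\nabla w,\ \nabla x_2-\cot(\theta-\theta_0)\nabla\theta\big\rangle .
\]
The set $U$ stays within bounded distance of $\cB$. So $w\to-\infty$ on $\partial U$ and at infinity, which contradicts the strong maximum principle. Hence $\theta_2-\theta_1<\pi$.

In an oriented orthonormal frame, the matrix $(dz_j(e_a))$ is unitary with determinant $e^{i\theta}$. So $e^{-i\theta}\nabla z_1$ is $\nabla\bar z_2$ rotated by a right angle. Its imaginary part is therefore orthogonal to $\nabla\theta$, that is,
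\[
\langle\nabla z_1,\nabla\theta\rangle\in e^{i\theta}\R .
\]
Let $\gamma_\epsilon$ be the curve \eqref{eq:gamma} for the interval $(\theta_1-\epsilon,\theta_2+\epsilon)$, and put $k_\epsilon=\Imm(\overline{\gamma_\epsilon(\theta)}z_1)$. Since $\gamma_\epsilon'\in e^{i\theta}\R$, the cross term in $\cL k_\epsilon$ vanishes, and
\[
\cL k_\epsilon=\kappa_\epsilon^{-2}|\nabla\theta|^2k_\epsilon .
\]
So $|k_\epsilon|$ is subharmonic, with linear growth. By (M1), for $p\in L$ and $s>0$,
\[
k_\epsilon(p)^2\le\frac1{4\pi s}\int_Lk_\epsilon^2\,e^{-|z-z(p)-sT|^2/4s}.
\]
Take $\epsilon=e^{-s}$ and let $s\to\infty$. By \eqref{eq:gammabd}, $|k_\epsilon|\le C\sqrt s\,|z_1|$ everywhere. So the region $\{x_2\le s/2\}$ contributes $o(1)$. On $\{x_2\ge s/2\}$ the hypothesis gives
\[
|k_\epsilon|\le|\gamma_\epsilon|\,|\Imm(e^{-i\theta}z_1)|+\kappa_\epsilon|z_1|\le Ce^{-cs}(1+|z_1|).
\]
Hence $\Imm(\overline{\gamma(\theta)}z_1)\equiv0$. That is, $z_1=r\gamma(\theta)$ for a smooth real function $r$ on $L$.

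Put $b=x_2-\frac12(|\gamma|^2-r^2)$. By \eqref{eq:gamma}, $dz_2=db-r\,dr+\bar\gamma\gamma'd\theta$. The Lagrangian condition becomes $db\wedge d\theta=0$, and then
\[
\Omega|_L=\gamma\,dr\wedge db+(r^2+|\gamma|^2)\gamma'\,dr\wedge d\theta .
\]
Since $\Imm(e^{-i\theta}\Omega)=0$ on $L$, we get $\kappa\,dr\wedge db=0$. Since $\Omega|_L\ne0$, we get $dr\wedge d\theta\neq0$. Thus $db=0$. So $L$ covers the simply connected surface $\cJ+bT$, and equals it.
\end{proof}

\subsection{Convergence of the necks}

\begin{proposition}\label{prop:neck}
Let $\{i,j\}\in S$. As $s\to-\infty$, the flows $\cM-(sT_{ij},s)$ converge smoothly, and one of the following holds.
\begin{enumerate}
\item The limit is $\Pi_i\cup\Pi_j$.
\item The pair is admissible, the limit is $\cJ_{ij}$, and the potential over $\cJ_{ij}$ tends to $0$ locally smoothly.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose coordinates in which $\Pi_i,\Pi_j$ have the form \eqref{eq:normal}. Then $T_{ij}=\partial_{x_2}$. These translations preserve the two planes and the cone $\cB_{ij}$. By \eqref{eq:T}, they change the two recentered primitives by the same constant. The other planes and cones go to infinity.

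Take a subsequential Brakke limit. It satisfies \eqref{eq:outside}. So it converges to $\Pi_i\cup\Pi_j$ as $t\to-\infty$, and its entropy is $2$. A point of density $2$ would make it backward self-similar about that point. This is impossible, because $\Pi_i$ and $\Pi_j$ are disjoint. By Lemma~\ref{lem:reg}, the convergence is smooth.

On the limit, $y_2+\theta$ is caloric and tends to $0$ as $t\to-\infty$, so it vanishes by (M1). Thus the limit translates with velocity $T_{ij}$. If $\theta$ is locally constant, the limit is static and equals $\Pi_i\cup\Pi_j$.

Otherwise $\theta$ is nonconstant on some component. By (M1), both angles occur in the tangent flow at infinity of this component. So it has entropy $2$ and is the whole limit. By (M1) and the strong maximum principle, the range of $\theta$ is the open interval between $\theta_i$ and $\theta_j$. By Proposition~\ref{prop:rigid}, the pair is admissible and the limit is a time shift of $\cJ_{ij}$. By \eqref{eq:outside}, the limit of the recentered primitives has the asymptotic constants $b_i,b_j$. So the shift is zero and the primitives agree.

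There are thus at most two subsequential limits. The set of limits is connected, because the translated flows depend continuously on $s$. So there is only one.
\end{proof}

Let $G$ be the graph whose edges are the pairs in case (2). In case (1), there is no neck point within $C_1$ of $tT_{ij}$ for $t\ll0$. So in Proposition~\ref{prop:loc} and in \eqref{eq:outside} we may, and will, use only the edges of $G$.

\section{Classification}

\subsection{Existence}\label{sec:exist}
Fix $(P_i,\theta_i,a_i,b_i)$ and a graph $G$ of admissible pairs, for the moment not necessarily connected. For each edge choose a thin circular cone about the ray $\{sT_{ij}:s<0\}$. We take these cones so that, away from the origin, they meet neither each other nor any third plane $P_l$. Let $\chi_{ij}(z,t)$ be a cut-off function which is homogeneous of degree zero in $(z,t)$. We require that it is supported in the part of the cone where $|z|\ge|T_{ij}||t|/4$, and that it equals $1$ near $\{sT_{ij}:s\le t\}$.

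On the support of $d\chi_{ij}$, Lemma~\ref{lem:J}(1) shows that $\cJ_{ij}$ consists of graphs over $\Pi_i$ and $\Pi_j$ with potentials of size $O(e^{-c(|z|+|t|)})$. For $t\ll0$ we define $N_t$ by modifying $\bigsqcup\Pi_i$ as follows. Where $\chi_{ij}=1$, we replace $\Pi_i\cup\Pi_j$ by $\cJ_{ij}$. Where $0<\chi_{ij}<1$, we use the graphs of these potentials multiplied by $\chi_{ij}$.

The family $\cN=(N_t)$ is exact and has bounded geometry. Its error satisfies $\mathfrak e=O(e^{ct})$, uniformly in space and with all derivatives. Moreover, $N_t$ is connected if and only if $G$ is.

\begin{proposition}\label{prop:exist}
For $t_0\ll0$, equation \eqref{eq:pot} has a solution $f_*$ on $\cN\cap\{t\le t_0\}$ which is $O(e^{ct})$ with all derivatives.
\end{proposition}

\begin{proof}
Let $\|\cdot\|_k$ be the supremum, over unit parabolic balls, of $e^{-ct}$ times the parabolic $C^{k,1/2}$ norm. Given $g$, solve $\heat f=g$ with zero data at time $-j$. The maximum principle gives $|f|\le c^{-1}\|g\|_0e^{ct}$, and Schauder estimates give $\|f\|_2\le C\|g\|_0$. Letting $j\to\infty$, we obtain a bounded right inverse of $\partial_t-\Delta$.

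On a fixed ball of the norm $\|\cdot\|_2$, the map $f\mapsto Q(\nabla f,\nabla^2f)$ has Lipschitz constant $O(e^{ct_0})$ into $\|\cdot\|_0$. So \eqref{eq:pot} is solved by contraction. Higher derivatives follow from Schauder estimates.
\end{proof}

The graph of $f_*$ is the Lagrangian trombone. It is exact, with bounded angle and bounded curvature. Its area in $B_R$ is at most $C(R+|t|)^2$, and in $B_{c|t|}$ it is exponentially close to $\bigcup\Pi_i$. So every Gaussian density ratio tends to $m$ as $t\to-\infty$, and the entropy is $m$.

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
Let $\cM$ be as in Theorem~\ref{thm:main}. Let $\cN$ be built from the planes and primitives of Proposition~\ref{prop:exp} and the graph $G$ of Section~4. Then $\cM$ is the graph of $f_*$ for $t\ll0$.
\end{theorem}

\begin{proof}
Take $\Lambda$ so large that, for $t\ll0$, each $\cB_{ij}(t)$ lies well inside $\{\chi_{ij}=1\}$. We also require that in $B_{2|t|/\Lambda}$ the surface $N_t$ is $\bigcup\Pi_i$ and Theorem~\ref{thm:asymp} applies. Then fix a small $\epsilon>0$.

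Call $X=(z,t)$ \emph{good} if there is a function $f$ on $\cN\cap(B_2(z)\times[t-1,t])$ with the following properties.
\begin{itemize}
\item $\|f\|_{C^3}\le\epsilon$.
\item The graph of $f$, with its angle and primitive, is part of $\cM$.
\item This graph contains $\cM\cap(B_1(z)\times[t-1,t])$.
\end{itemize}
By Lemma~\ref{lem:J}, the map $(z,\theta')$ embeds $N_t$ with a tubular neighborhood of uniform size. So the local potentials at good points fit together to a single function $f$. All points with $|z|\le2|t|/\Lambda$ and $t\ll0$ are good, and there $f\to0$ uniformly as $t\to-\infty$.

\emph{Step 1: a barrier estimate.} Suppose that all points of $\cP(X,d)$ are good. Subtracting the equations \eqref{eq:pot}, we see that $f-f_*$ satisfies a linear equation without zeroth order term. Its coefficients differ from those of the heat equation on $\cN$ by $O(\epsilon)$. For small $\epsilon$ and $t\ll0$, the strict inequality \eqref{eq:Psi} shows that $\Psi$ is a supersolution.

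We have $|f-f_*|\le2\epsilon\Psi$ on the lateral boundary of the cone. On its time slices, which are compact, $f-f_*\to0$ uniformly as $t\to-\infty$. By the maximum principle,
\begin{equation}\label{eq:barrier}
|f-f_*|\le2\epsilon\Psi\qquad\text{on }\cP(X,d).
\end{equation}

\emph{Step 2: all points with $t\ll0$ are good.} Suppose not. As in Proposition~\ref{prop:loc}, we find points $X_k=(z_k,t_k)$ with $t_k\to-\infty$ which are not good, while all points of $\cP((z_k,t_k-1),0)$ are good. After passing to a subsequence, there are three cases.

Suppose that the distance from $z_k$ to $\bigcup\cB_{ij}(t_k)$ tends to infinity. By \eqref{eq:outside} and Lemma~\ref{lem:J}(1), the potentials of both $\cM$ and $\cN$ over the planes tend to zero near $X_k$. So $X_k$ is good for large $k$.

Suppose that $|z_k-t_kT_{ij}|$ is bounded for some edge. Then $X_k$ is good for large $k$ by Proposition~\ref{prop:neck}.

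In the remaining case, $z_k$ stays within bounded distance of one cone $\cB_{ij}(t_k)$, and its distance from the vertex tends to infinity. By Lemma~\ref{lem:J}(2), $\cN-X_k$ subconverges to a single static plane $\Pi$ or to the empty set. Consider a Brakke limit of $\cM-X_k$. In the past cone it is a graph over the limit of $\cN-X_k$. By \eqref{eq:barrier}, its potential decays exponentially as $t\to-\infty$ in every parabolic region. So the Brakke limit is empty, or it has entropy one and is asymptotic to $\Pi$. In the first case, \eqref{eq:H} shows that $\cM$ has no points near $X_k$. In the second, White's theorem gives smooth convergence to $\Pi$. The limiting potential then has $\nabla f=0$ and $\partial_tf=0$, so it vanishes. Again $X_k$ is good for large $k$.

Each case is a contradiction.

\emph{Step 3: conclusion.} For $t\ll0$, estimate \eqref{eq:barrier} now holds for every $X$ and every $d$. Letting $d\to\infty$ gives $f=f_*$.
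\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exist}]
By Theorem~\ref{thm:unique}, $L_t$ is diffeomorphic to $N_t$ for $t\ll0$. So $G$ is connected, and $\cM$ is the trombone of a datum. Every datum has a trombone by Proposition~\ref{prop:exist}. The datum is recovered from the flow by Propositions~\ref{prop:exp} and~\ref{prop:neck}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:new}]
We choose the planes inductively. Given $P_1,\dots,P_i$, take a line $\ell_i\subset P_i$ lying in no earlier plane. Let $P_{i+1}$ be the Lagrangian plane through $\ell_i$ with angle $\theta_{i+1}\in(\theta_i,\theta_i+\pi/m)$. For all but finitely many $\theta_{i+1}$, it contains none of the earlier intersection lines. For generic offsets, the pairs $\{i,i+1\}$ are admissible, and they form a connected graph.

The angle of the resulting trombone lies in $[\theta_1,\theta_m]$ by (M1). So the flow is almost calibrated and not static. If it translated, its velocity would lie in every $P_i$, which is impossible for $m\ge3$.
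\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mult}]
Suppose that the angles are distinct. Let $\ell$ be a linear function vanishing on $P$. By Theorem~\ref{thm:asymp} and (M1), $(\ell-\max_i\ell(a_i))_+$ vanishes on $\cM$. This proves the inclusion in (2). If $v\in P$ and $Jv$ is orthogonal to all $a_i-a_j$, then $Jv$ is everywhere normal to $L_t$. So $v$ is everywhere tangent. These vectors span at least $n-m+1$ dimensions, and the flow splits along them.

Let $m=2$. If there is one angle, then $\theta$ is constant by (M1). Otherwise the flow is the product of a curve shortening flow and $\R^{n-1}$. We have $a_1\ne a_2$, since $L_t$ is connected and is not a plane. By (M1) again, the projection of $z$ to $P^\perp$ equals
\[
a_1+\frac{\theta-\theta_1}{\theta_2-\theta_1}(a_2-a_1).
\]
So the angle of the curve is a nonconstant affine function of its position. The curve therefore translates, and it is a grim reaper.
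\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:low}]
A tangent flow at infinity is a sum of at most two planes. If there is one angle, the flow is static. If there are two angles and the planes coincide, Corollary~\ref{cor:mult} applies. Otherwise Theorem~\ref{thm:unique} applies, and $G$ is a single edge. The translator $\cJ_{12}$ has the same datum, so it agrees with $\cM$ for $t\ll0$. By (M1), the identity $y_2+\theta=0$ persists, and the flow translates for all time.
\end{proof}

\begin{thebibliography}{CSSZ2}
\bibitem[AY]{AY} S.~Angenent and Q.~You, \emph{Ancient solutions to curve shortening with finite total curvature}, Trans. Amer. Math. Soc. 374 (2021), 863--880.
\bibitem[BLT]{BLT} T.~Bourni, M.~Langford and G.~Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem[CSSZ1]{CSSZ1} K.~Choi, D.-H.~Seo, W.-B.~Su and K.-W.~Zhao, \emph{Uniqueness of tangent flows at infinity for finite-entropy shortening curves}, arXiv:2405.10664.
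\bibitem[CSSZ2]{CSSZ2} K.~Choi, D.-H.~Seo, W.-B.~Su and K.-W.~Zhao, \emph{Classification of ancient finite-entropy curve shortening flows}, arXiv:2603.09112.
\bibitem[DHS]{DHS} P.~Daskalopoulos, R.~Hamilton and N.~Sesum, \emph{Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. 84 (2010).
\bibitem[E]{E} K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem[H]{H} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem[JLT]{JLT} D.~Joyce, Y.-I.~Lee and M.-P.~Tsui, \emph{Self-similar solutions and translating solitons for Lagrangian mean curvature flow}, J. Differential Geom. 84 (2010).
\bibitem[LLS]{LLS} B.~Lambert, J.~D.~Lotay and F.~Schulze, \emph{Ancient solutions in Lagrangian mean curvature flow}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021); arXiv:1901.05383.
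\bibitem[LSS]{LSS} J.~D.~Lotay, F.~Schulze and G.~Sz\'ekelyhidi, \emph{Ancient solutions and translators of Lagrangian mean curvature flow}, Publ. Math. IH\'ES 140 (2024); arXiv:2204.13836.
\bibitem[N]{N} A.~Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. 168 (2007).
\bibitem[T]{T} \emph{Classification of Lagrangian translators with a two-plane blow-down}, arXiv:2612.14309.
\bibitem[W]{W} B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).
\end{thebibliography}

\end{document}
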